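\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{ass}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{prob}{Problem}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\NUE}{NUE}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak}

\title[Non-ergodic directions on covers]{Non-ergodic directions on covers of non-arithmetic lattice surfaces}
\author{Claude}
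\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a branched cover of a non-arithmetic lattice surface, either every minimal direction is uniquely ergodic or the non-ergodic directions have Hausdorff dimension one-half. No condition is placed on the degree, the monodromy, or the position of the branch points.
\end{abstract}

\maketitle

\section{Introduction}

A translation surface $X$ carries a straight line flow in each direction. Let $\NE(X)$ be the set of directions in which area is not ergodic, and let $\NUE(X)$ be the set in which the flow is not uniquely ergodic. Both lie in the set of directions that diverge on average under Teichm\"uller geodesic flow. Apisa and Masur \cite{AM} showed that this larger set always has Hausdorff dimension $\frac12$. They asked whether the dimension of $\NUE(X)$ is always $0$ or $\frac12$ \cite[Problem 1]{AM}, and the same question appears in Chaika-Masur \cite{CM}.

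Let $\Aff(Y)$ be the group of orientation preserving affine automorphisms of a translation surface $Y$. Their derivatives form the Veech group of $Y$. If this group is a lattice in $\SL(2,\R)$, then $Y$ is a \emph{lattice surface}. It is \emph{non-arithmetic} if it is not a branched cover of a torus. We answer the question for all branched covers of these surfaces.

\begin{theorem}\label{T1}
Let $X$ be a branched cover of a non-arithmetic lattice surface. Exactly one of the following holds.
\begin{enumerate}
\item Every minimal direction is uniquely ergodic. In particular, $\NUE(X)$ is countable.
\item Both $\NE(X)$ and $\NUE(X)$ have Hausdorff dimension $\frac12$.
\end{enumerate}
\end{theorem}

The alternative is decided at one fixed scale. To explain this, let $Y$ have unit area and let $\Sigma$ be its set of zeros. Let $\pi:X\to Y$ be a connected cover of degree $d$ that is unbranched outside $B=\Sigma\cup\{p_1,\dots,p_n\}$, and let $m$ be the area measure of $X$, normalized to have mass one. For $\psi\in\Aff(Y)$ the map $\psi\pi:X\to Y$ is another such cover. Its distinguished set is $\psi(B)$, and it induces the same measure $m$.

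\begin{defn}
A \emph{labeling at scale $\eps$} for $\pi$ is a measurable function from $X$ to a finite set that is locally constant outside the preimage of the closed $\eps$-neighborhood of $B$. It is a \emph{$k$-splitting} if it takes $k$ values, each on a set of measure at least $\frac1{2d}$.
\end{defn}

For example, $k$ copies of $Y$ glued cyclically along a slit of length $\eps$ have a $k$-splitting at scale $\eps$.

\begin{theorem}\label{T2}
For each non-arithmetic lattice surface $Y$ and each $n$ and $d$ there is an $\eps_0>0$ with the following property. Given $\pi:X\to Y$ as above, let $k$ be the largest integer such that $\psi\pi$ has a $k$-splitting at scale $\eps_0$ for some $\psi\in\Aff(Y)$.
\begin{enumerate}
\item No minimal direction on $X$ has more than $k$ ergodic invariant probability measures.
\item If $k\ge2$, then the minimal directions with exactly $k$ such measures form a subset of $\NE(X)$ of Hausdorff dimension $\frac12$.
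\end{enumerate}
\end{theorem}

\noindent Here is an application to billiards.

\begin{coro}\label{C1}
Take two regular polygons with $5$ sides, or with the same number $N\ge7$ of sides, that share a wall. Open a door in the common wall. For every sufficiently narrow door, the non-ergodic directions of the billiard flow have Hausdorff dimension $\frac12$.
\end{coro}

\begin{rem}
Corollary \ref{C1} is false for two squares. There, by Cheung-Hubert-Masur \cite{CHM11}, the dimension depends on the continued fraction expansion of the width of the door, and it vanishes for all rational widths and for some irrational ones. The content of Theorem \ref{T2} is that no Diophantine obstruction survives when the base is non-arithmetic.
\end{rem}

\begin{rem}
The lower bound does not use the lattice property. It holds whenever the Veech group of $Y$ contains a parabolic element and a hyperbolic element of irrational trace; see Theorem \ref{T3}.
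\end{rem}

\begin{rem}
We do not solve the problem of Apisa and Masur in full. Theorem \ref{T1} says nothing about torus covers, or about surfaces that cover no lattice surface.
\end{rem}

\subsection*{Connection with Previous Results}

Masur \cite{Ma} proved that $\NUE(X)$ has Hausdorff dimension at most $\frac12$ for every $X$, so only lower bounds are at issue. For almost every surface of genus at least two the dimension is positive by Masur-Smillie \cite{MS}. It equals $\frac12$ almost everywhere in $\mathcal H(2)$ by Athreya-Chaika \cite{AC}, in hyperelliptic components by Chaika-Masur \cite{CM}, and in further components of $\mathcal H(g-1,g-1)$ by Wei \cite{W26}.

Less is known about individual surfaces. Veech \cite{V69} found minimal non-ergodic directions on two tori glued along a slit, and Cheung \cite{Ch} showed that they can have dimension $\frac12$. The dichotomy between $0$ and $\frac12$ was proved for such surfaces in \cite{CHM11} and extended to more slits in \cite{W25}. Wei and Yang \cite{WY} obtained dimension $\frac12$ for the non-lattice surfaces in the non-arithmetic eigenform loci of $\mathcal H(1,1)$. These results all concern genus two.

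Both alternatives of Theorem \ref{T1} were known to occur among covers of lattice surfaces, in a qualitative form. Smillie-Weiss \cite{SW} gave non-lattice covers on which every minimal direction is uniquely ergodic, and Cheung-Hubert-Masur \cite{CHM08} gave covers with minimal directions that are not. Baron-Shuvaeva \cite{BS} study slit covers in a fixed direction.

We obtain invariant sets as limits of almost invariant sets with summable symmetric differences, as in \cite{MS}. The directions are organized in a tree, as in \cite{Ch} and \cite{AM}. The new ingredient is Proposition \ref{P:improve}, which improves \emph{any} labeling of small scale by an affine automorphism of polynomial size. It rests on the fact that a point cannot have rational height in too many cylinder decompositions of a non-arithmetic surface. A fact of this kind underlies the finiteness of periodic points proved by Gutkin-Hubert-Schmidt \cite{GHS}.

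\begin{prob}
Does Theorem \ref{T1} hold for every surface whose orbit closure has rank one and is not a locus of torus covers?
\end{prob}

\section{Cylinders and Cusp Vectors}\label{S:cusps}

The following assumption is in force until the end of Section \ref{S:child}.

\begin{ass}\label{A}
The surface $Y$ has unit area, and its Veech group $\Gamma$ contains a parabolic element and a hyperbolic element of irrational trace. The integers $n$ and $d$ are fixed.
\end{ass}

The constants $c,C>0$ and those implicit in $O(\cdot)$ depend only on $Y$, $n$ and $d$, and may change from line to line. We write $|\cdot|$ for Euclidean and operator norms, $\|\cdot\|$ for the distance to the nearest integer, and $v\times w$ for the determinant of two vectors. We use two standard facts.
\begin{itemize}
\item The fixed direction of a parabolic element of $\Gamma$ decomposes $Y$ into cylinders. A power of the element is the derivative of an affine multitwist that fixes their boundaries pointwise \cite{V89}.
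\item The trace of any hyperbolic element of $\Gamma$ generates the same number field $F$. The $\Q$-span of the absolute periods of $Y$ is a two-dimensional vector space over $F$ \cite{KS,Mc}.
\end{itemize}
By Assumption \ref{A}, $F\ne\Q$. Since $\Gamma$ is discrete, no line is fixed by both a parabolic and a hyperbolic element.

Fix an affine multitwist $P$. After replacing it by a positive or negative power, we may assume that the number of twists it makes in each cylinder is divisible by $d!$, and that its derivative is $x\mapsto x+(v_0\times x)v_0$ for some vector $v_0$.

\begin{defn}
A \emph{cusp vector} is an element of $\cV:=\Gamma v_0$. For $v=D\psi(v_0)$ set $P_v:=\psi P\psi^{-1}$. This is the multitwist with derivative $x\mapsto x+(v\times x)v$.
\end{defn}

Parallel cusp vectors agree up to sign, by discreteness. Let $U$ be the real multiple of the $\Q$-span of the absolute periods that contains $v_0$. It is a $\Gamma$-invariant, two-dimensional $F$-vector space containing $\cV$. Set $s:=\dim_\Q U$.

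For $v\in\cV$ let $S_v$ be the union of the saddle connections parallel to $v$. Suppose that $p$ lies in a cylinder of $Y\setminus S_v$ whose core curve has holonomy $\ell v$ with $\ell>0$. Its \emph{height} is $y_v(p):=v\times\zeta>0$, where $\zeta$ is the holonomy of a path in the cylinder from the bottom boundary to $p$. Set
\[ L_v(p):=d!\,\ell \qquad\text{and}\qquad \theta_v(p):=\frac{y_v(p)}{L_v(p)}\in\R/\Z, \]
and put $\theta_v:=0$ on $S_v$. As $v$ and $p$ vary, $L_v(p)$ takes only finitely many values. The total height of a cylinder is an integer multiple of $L_v$. For $a\in\Z$ the map $P_v^a$ slides $p$ along its leaf by $a\,y_v(p)\,v$. Therefore
\begin{equation}\label{E:slide}
P_v^a \text{ slides } p \text{ by } e\,L_v(p)\,v, \text{ for any real } e\equiv a\,\theta_v(p) \bmod 1 .
\end{equation}
Near $S_v$ we also use the \emph{signed height}, which is the primitive of $v\times dz$ that vanishes on $S_v$. It is congruent to $y_v$ modulo $L_v$.

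\begin{lemma}\label{L:color}
For every $R$ there is a finite set $\cP\subseteq\cV$ such that every coloring of $\cP$ with $R$ colors admits a monochromatic $\Q$-basis of $U$.
\end{lemma}

\begin{proof}
If not, then by compactness all of $\cV$ has an $R$-coloring in which no color class spans $U$. So $\cV$ lies in a finite union of proper $\Q$-subspaces. There is a smallest such union, and $\Gamma$ permutes its maximal subspaces. Hence a finite index subgroup $\Gamma'$ preserves a nonzero proper $\Q$-subspace $U'$.

For hyperbolic $A\in\Gamma'$ we have $A+A^{-1}=\operatorname{tr}(A)\,\mathrm{Id}$, so $U'$ is an $F$-subspace. It therefore spans a real line, which is fixed by $\Gamma'$. This is impossible, since $\Gamma'$ contains both parabolic and hyperbolic elements.
\end{proof}

The next lemma is the only place where $F\neq\Q$ is used.

\begin{lemma}\label{L:liouville}
Let $v_1,\dots,v_s$ be a $\Q$-basis of $U$. There is a constant $C$, depending on the basis, for which the following holds. Let $Q\ge2$, let $\delta\le Q^{-C}$, and let $\omega\in\R^2$ satisfy $|\omega|\le Q$. If every $v_j\times\omega$ is within $\delta$ of a rational number $q_j$ of denominator at most $Q$, then $|\omega|\le C\delta$.
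\end{lemma}

\begin{proof}
Fix $\alpha\in F\setminus\Q$ and write $\alpha v_j=\sum_l r_{jl}v_l$ with $r_{jl}\in\Q$. Taking cross products with $\omega$ gives
\[ \Big|\alpha q_j-\sum_l r_{jl}q_l\Big|=O(\delta). \]
The rational numbers $q_j$ and $\sum_l r_{jl}q_l$ have size $O(Q)$ and denominator $O(Q^s)$. If $q_j\ne0$, then Liouville's inequality bounds the left side from below by a fixed negative power of $Q$. So for $C$ large every $q_j$ vanishes. Since the $v_j$ span $\R^2$, we get $|\omega|=O(\delta)$.
\end{proof}

We will also use the following form of Kronecker's theorem.

\begin{lemma}[Cassels {\cite[Chapter V, Theorem XVII]{Ca}}]\label{L:cassels}
There is a $\gamma\in(0,1)$, depending only on $n$, with the following property. Let $n'\le n$, $\vartheta,t\in\R^{n'}$, $A>1$ and $0<\rho<1$. Suppose that
\[ \|\chi\cdot t\|\le\gamma\max\big(A\|\chi\cdot\vartheta\|,\ \rho|\chi|_\infty\big)\qquad\text{for all }\chi\in\Z^{n'}. \]
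Then there is an integer $a$ with $|a|\le A$ and $\|a\vartheta_i-t_i\|\le\rho$ for all $i$.
\end{lemma}

\begin{defn}\label{D:P}
A \emph{pattern} assigns to each $i\in\{1,\dots,n\}$ one of three statuses and one of the finitely many values of $L$, and it specifies a symmetric relation on $\{1,\dots,n\}$. From now on $\cP$ denotes the set given by Lemma \ref{L:color} when $R$ is the number of patterns.
\end{defn}

Since $\cP$ is finite, constants that depend on it depend only on $Y$, $n$ and $d$.

\section{Twisting a Labeling}\label{S:twist}

A large twist preserves a labeling as long as nearby branch points are moved by nearly the same amount.

\begin{lemma}\label{L:twist}
Let $r>0$ be small, let $\lambda$ be a labeling at scale $r$ for $\pi$, and let $v\in\cP$ and $a\in\Z$. Suppose that $\{1,\dots,n\}$ is partitioned into sets $G_0,\dots,G_b$, with $G_0$ possibly empty, and that there are numbers $\tau_0=0,\tau_1,\dots,\tau_b$ satisfying the following.
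\begin{enumerate}
\item If $i\in G_l$, then $\|a\theta_v(p_i)-\tau_l\|\le r$.
\item If $l\ge1$, then the points $p_i$ with $i\in G_l$ lie in a single cylinder. Their heights differ by at least $r^{2/3}$ from the heights of its two boundaries, and from the heights of all other $p_{i'}$ in it.
\end{enumerate}
Then $P_v^a\pi$ has a labeling at scale $O(r)$ that agrees with $\lambda$ outside a set of measure $O(r)$.
\end{lemma}

\begin{proof}
Let $N$ be the closed $r$-neighborhood of $B$. Consider one cylinder, with total height $h$ and $L_v=L$. Call $0$, $h$, and the heights of the $p_i$ in this cylinder \emph{special}. By (1) and (2), piecewise linear interpolation gives a continuous function $f:[0,h]\to\R$ with these properties:
\begin{itemize}
\item $f(0)=f(h)=0$, and $f(y)\equiv ay \bmod L$ at every special height $y$;
\item $|f-\tau_lL|\le Lr$ at all heights attained by the $r$-ball about $p_i$, for $i\in G_l$;
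\item $|f|\le Lr$ at all heights attained by the $r$-balls about $\Sigma$.
\end{itemize}
The second condition for $l=0$ includes balls centered in other cylinders or on $S_v$. Set $g(y):=ay-f(y)$.

Do this in every cylinder. Let $h_f$ and $h_g$ be the homeomorphisms of $Y$ that slide the leaf at height $y$ by $f(y)v$ and by $g(y)v$. Then $P_v^a=h_fh_g$. The map $h_g$ fixes the leaves at special heights pointwise, so it fixes $B$. On each ball making up $N$, the map $h_f$ is within $O(r)$ of the identity or of a rigid rotation of the cylinder that contains the ball. Hence $h_f(N)$ lies in an $O(r)$-neighborhood of $h_f(B)=P_v^a(B)$.

The region between two consecutive special heights contains no branch point. Its preimage in $X$ is a union of cylinders, each covering it with degree at most $d$. The circumference of each of them divides $L|v|$. Since $g\in L\Z$ at special heights, sliding the leaves of these cylinders by $g(y)v$ is a product of Dehn twists that extends by the identity to their boundaries. We obtain a homeomorphism $\tilde h$ of $X$ with $\pi\tilde h=h_g\pi$.

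Set $\lambda':=\lambda\circ\tilde h$. It is locally constant at $x$ unless $h_g\pi(x)\in N$, that is, unless $P_v^a\pi(x)\in h_f(N)$. So it is a labeling at scale $O(r)$ for $P_v^a\pi$. Finally, $\tilde h$ moves points along leaves, and $\lambda$ is constant on every leaf whose image misses $N$. The remaining leaves cover a set of measure $O(r)$.
\end{proof}

\section{Every labeling can be improved}\label{S:improve}

The main result of this section is the following.

\begin{prop}\label{P:improve}
There are constants $\eps_1,c,C>0$ with the following property. Let $\lambda$ be a labeling for $\pi$ at scale $\eps\le\eps_1$. Then there is a $\psi\in\Aff(Y)$ with $|D\psi|\le\eps^{-C}$ such that $\psi\pi$ has a labeling at scale $\eps^2$ that agrees with $\lambda$ outside a set of measure $\eps^c$.
\end{prop}

Fix $\varphi\in\Aff(Y)$ with hyperbolic derivative, and let $u$ be a unit vector in its contracting direction. No cusp vector is parallel to $u$. The plan is to line up each cluster of branch points in the direction $u$ with one twist, and then to contract with $\varphi$. Rational relations among heights may obstruct the twist, so we first destroy them with $s-1$ preliminary twists.

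\begin{proof}
We use a large constant $K$, which is chosen in Step 5. No exponent that appears before then depends on $K$. The number $\eps_1$ is chosen last, small enough for all the estimates.

\step{Step 1: Choose two scales and a basis of cusp vectors.}

Make a list of the following numbers:
\begin{itemize}
\item the distances between points of $B$;
\item for $v\in\cP$, the difference in height between each $p_i$ and the nearer boundary of its cylinder, taken to be $0$ if $p_i\in S_v$;
\item for $v\in\cP$, the differences in height between points $p_i,p_{i'}$ in a common cylinder.
\end{itemize}
The list has at most $N_0$ entries, for a constant $N_0$. By the pigeonhole principle there are
\[ \sigma\in\big[\eps,\ \eps^{2^{-N_0}}\big]\qquad\text{and}\qquad\rho\in\big[\eps^{8K^{N_0}},\ \eps^{8}\big] \]
such that no entry lies in $(\sigma,\sqrt\sigma)$ or in $(\rho^K,\rho)$.

Being within distance $\sigma$ is then an equivalence relation on $B$. Call its classes \emph{clusters}. Distinct clusters are at least $\sqrt\sigma$ apart, and each contains at most one zero.

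Fix $v\in\cP$. Call $i$ \emph{pinned} if the second number above is at most $\sigma$, and \emph{negligible} if it is at most $\rho^K$. So $i$ is negligible, pinned but not negligible, or unpinned. Call two unpinned indices \emph{linked} if their points lie in the same cylinder and differ in height by at most $\sigma$. This is an equivalence relation.

The three statuses, the linking relation, and the values $L_v(p_i)$ for non-negligible $i$ define a pattern; for negligible $i$ we record a fixed value of $L$. By Definition \ref{D:P} there is a $\Q$-basis $v_1,\dots,v_s\in\cP$ of $U$ whose members all have the same pattern. They are pairwise non-parallel. From now on we use only these vectors, and we write $L_i$ for the common value of $L_{v_j}(p_i)$.

Choose a \emph{leader} in each class of linked indices. Let $I$ be the set of non-negligible indices, and let $I'\subseteq I$ consist of those that are not leaders.

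\step{Step 2: The small heights are linear in the cusp vector.}

For pinned $i$, let $\eta_i(v_j)$ be the signed height of $p_i$. For unpinned $i$, let it be the height of $p_i$ minus the height of its leader. We claim that there are vectors $\xi_i\in\R^2$ with
\begin{equation}\label{E:xi}
\eta_i(v_j)=v_j\times\xi_i\qquad\text{for all } i \text{ and } j.
\end{equation}

Fix $i$. For each $j$ there is a path of bounded length ending at $p_i$ whose holonomy $\zeta_j$ satisfies $v_j\times\zeta_j=\eta_i(v_j)$. It starts at a zero if $i$ is pinned, and at the leader otherwise. The differences $\zeta_j-\zeta_1$ are periods of relative cycles of bounded length, so they belong to a fixed finite set. Hence the linear system
\[ v_j\times(\zeta+\zeta_j-\zeta_1)=0\qquad(1\le j\le s) \]
in the unknown $\zeta$ belongs to a fixed finite list of systems. The vector $\zeta_1$ solves it up to an error $O(\sigma)$. When $\sigma$ is small, the system must therefore have an exact solution $\zeta^*$. Then $\xi_i:=\zeta_1-\zeta^*$ satisfies \eqref{E:xi}.

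It follows from \eqref{E:xi} that $\xi_i=O(\sigma)$ for all $i$, that $\xi_i=O(\rho^K)$ for negligible $i$, and that $\xi_i=0$ for leaders.

Two points $p_i,p_{i'}$ in the same cluster are both pinned or are linked, because no entry of the list lies in $(\sigma,\sqrt\sigma)$. Comparing cross products with the $v_j$, we obtain:
\begin{itemize}
\item[$(\ast)$] If a cluster contains a zero, then the segment from the zero to a point $p_i$ of the cluster has holonomy $\xi_i$. Otherwise, the segment between points $p_{i'}$ and $p_i$ of the cluster has holonomy $\xi_i-\xi_{i'}$.
\end{itemize}

We will now move the points by twists, and keep calling them $p_i$. After each twist we add to $\xi_i$ the displacement of $p_i$, and if $i$ is unpinned we subtract the displacement of its leader.

For $e\in\R^I$ define $\bar e\in\R^{I'}$ by $\bar e_i:=e_i$ if $i$ is pinned, and $\bar e_i:=e_i-e_l$ if $i$ has leader $l$. For $\chi\in\Z^{I'}$ set
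\[ \omega_\chi:=\sum_{i\in I'}\frac{\chi_i}{L_i}\,\xi_i. \]
Suppose that $e_i\equiv a\,\theta_{v_j}(p_i)\bmod 1$ for all $i\in I$. Linked indices have the same $L_i$, so \eqref{E:xi} and \eqref{E:slide} give
\begin{equation}\label{E:omega}
\chi\cdot\bar e\equiv a\,(v_j\times\omega_\chi)\bmod 1,
\qquad\text{and } P_{v_j}^a \text{ adds } (\chi\cdot\bar e)\,v_j \text{ to } \omega_\chi .
\end{equation}

\step{Step 3: Destroy relations with $s-1$ twists that barely move the points.}

Let $\gamma$ be as in Lemma \ref{L:cassels}, and let $\cX$ be the set of $\chi\in\Z^{I'}$ with $|\chi|_\infty\le(\gamma\rho)^{-1}$. Let $\delta:=\rho^{C_1}$, where the constant $C_1$ is chosen in Step 4. Put $Q_s:=1$ and $\delta_s:=\delta$. For $j=s-1,\dots,1$ put
\[ M_j:=4Q_{j+1}^2\,\#\cX+1,\qquad Q_j:=\lceil M_j\rho^{-2}\rceil^{\,n},\qquad\delta_j:=\frac{2\delta_{j+1}}{|v_{j+1}\times v_j|}. \]
All $M_j$ and $Q_j$ are at most $\rho^{-C}$, with $C$ independent of $C_1$, and all $\delta_j$ are $O(\delta)$.

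We perform twists about $v_1,\dots,v_s$ in this order. Call $\chi\in\cX$ \emph{$j$-resonant} if, just before the $j$th twist, $v_j\times\omega_\chi$ is within $\delta_j$ of a rational number of denominator at most $Q_j$.

Let $j<s$. By Dirichlet's theorem there are an integer $1\le a_0\le Q_j$ and a vector $e\in\R^I$ such that
\[ e_i\equiv a_0\,\theta_{v_j}(p_i)\bmod1\qquad\text{and}\qquad|e|_\infty\le\rho^2/M_j. \]
The $j$th twist will be $P_{v_j}^{ka_0}$ for some $1\le k\le M_j$. By \eqref{E:omega} it adds $k\Delta_\chi$ to $v_{j+1}\times\omega_\chi$, where
\[ \Delta_\chi:=(\chi\cdot\bar e)(v_{j+1}\times v_j)\qquad\text{and}\qquad M_j|\Delta_\chi|=O(\rho). \]

Suppose that $|\chi\cdot\bar e|>\delta_j$, so that $|\Delta_\chi|>2\delta_{j+1}$. As $k$ varies, the new values of $v_{j+1}\times\omega_\chi$ lie in an interval of length at most $1$. At most $4Q_{j+1}^2$ rationals of denominator at most $Q_{j+1}$ are within distance $1$ of this interval. Each of them is within $\delta_{j+1}$ of at most one of the values. By the choice of $M_j$, some $k$ makes none of these $\chi$ $(j+1)$-resonant. We use that $k$.

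With this choice, every $(j+1)$-resonant $\chi$ satisfies $|\chi\cdot\bar e|\le\delta_j$. By \eqref{E:omega}, such a $\chi$ is $j$-resonant, with denominator dividing $a_0$. Moreover, the $j$th twist changes $\omega_\chi$ by only $O(M_j\delta)$.

We check that the setup survives these twists. The points indexed by $I$ move by $O(\rho^2)$. They started at height at least $\rho$ from every $S_{v_j}$, so they stay in their cylinders and the numbers $L_i$ do not change. For negligible $i$, the twist $P_{v_j}^a$ slides $p_i$ by $a(v_j\times\xi_i)v_j$, and so multiplies the bound on $|\xi_i|$ by $O(1+|a|)$. We will choose $K$ so that these displacements and the vectors $\xi_i$ remain $O(\rho^2)$.

Hence \eqref{E:xi} and $(\ast)$ persist. Lemma \ref{L:twist} applies to each twist, with all indices in $G_0$ and $r=O(\sigma)$. After the $s-1$ twists we have a labeling at scale $O(\sigma)$ that differs from $\lambda$ on a set of measure $O(\sigma)$.

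\step{Step 4: The relations that remain are harmless.}

Let $\chi\in\cX$ satisfy $\|v_s\times\omega_\chi\|\le\delta$, so that it is $s$-resonant. By Step 3 it is $j$-resonant for every $j$, and the first $s-1$ twists changed $\omega_\chi$ by at most $\rho^{-C}\delta$ in total. So the current $\omega_\chi$ has size at most $\rho^{-C}$, and every $v_j\times\omega_\chi$ is within $\rho^{-C}\delta$ of a rational of denominator at most $\rho^{-C}$. Here $C$ does not depend on $C_1$. If $C_1$ is large enough, Lemma \ref{L:liouville} applies and gives
\begin{equation}\label{E:harmless}
|\omega_\chi|\le\rho^2 .
\end{equation}

\step{Step 5: Line up the clusters.}

For $i\in I'$ write $\xi_i=x_iv_s+x_i'u$, and set
\[ \vartheta_i:=\frac{v_s\times\xi_i}{L_i},\qquad t_i:=-\frac{x_i}{L_i},\qquad A:=\frac1{\gamma\delta}. \]
Then $\chi\cdot\vartheta=v_s\times\omega_\chi$ and $|\chi\cdot t|=O(|\omega_\chi|)$.

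We check the hypothesis of Lemma \ref{L:cassels}. It holds trivially if $\chi=0$. If $\chi\notin\cX$ or $\|\chi\cdot\vartheta\|>\delta$, then its right side is at least $1$. In the remaining case \eqref{E:harmless} gives $|\chi\cdot t|=O(\rho^2)$, which is less than $\gamma\rho$.

So there is an integer $a$ with $|a|\le A$ and $\|a\vartheta_i-t_i\|\le\rho$ for all $i\in I'$. The $s$th twist is $P_{v_s}^a$. All $s$ exponents are now bounded by a power of $\rho^{-1}$ that does not depend on $K$. Choose $K$ so large that the vectors $\xi_i$ of negligible indices, and the displacements of their points, are $O(\rho^2)$ throughout.

Under the last twist each pinned point moves by $O(\sigma)$. Each class of linked points is rotated with its leader, up to an error $O(\sigma)$. With these displacements, $(\ast)$ persists and
\begin{equation}\label{E:aligned}
\xi_i\in\R u+O(\rho)\qquad\text{for every } i .
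\end{equation}

Apply Lemma \ref{L:twist} with $r=O(\sigma)$. Take $G_0$ to be the set of pinned indices and the other $G_l$ to be the linked classes, with $\tau_l$ the value of $a\theta_{v_s}$ at the leader. Hypothesis (2) holds because the relevant height differences are at least $\frac12\sqrt\sigma$. We again have a labeling at scale $O(\sigma)$ that differs from $\lambda$ on a set of measure $O(\sigma)$.

The clusters have diameter $O(\sigma)$, and distinct clusters are still at least $c\sqrt\sigma$ apart. Indeed, two clusters in the same $G_l$ have moved together up to $O(\sigma)$, and two clusters in different $G_l$ are separated by their heights.

\step{Step 6: Contract.}

In each cluster choose a center, which is the zero if there is one. Let $D$ be the disc of radius $C\sigma$ about it. For suitable $C$ these discs are embedded and disjoint, and the labeling is locally constant outside their preimages.

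By $(\ast)$ and \eqref{E:aligned}, the cluster lies in a set $T$ in the interior of $D$ that is the $O(\rho)$-neighborhood of a union of segments leaving the center in the directions $\pm u$. The set $T$ is star-shaped, so $D\setminus T$ is an annulus without branch points. The labeling therefore extends from the boundary of $D$ to a locally constant function over $D\setminus T$. This changes it on a set of measure $O(\sigma^2)$.

Choose $q\ge0$ with $|D\varphi^q|$ comparable to $\rho^{-1/2}$. The map $\varphi^q$ contracts the segments by a factor $O(\rho^{1/2})$, and it expands their neighborhood to width $O(\rho^{1/2})$. So $\varphi^q(T)$ lies within $O(\rho^{1/2})=O(\eps^4)$ of the image of the center, and we have a labeling at scale $\eps^2$.

Let $\psi$ be the composition of the $s$ twists and $\varphi^q$. Then $|D\psi|\le\rho^{-C}$. The bounds on $\rho$ and $\sigma$ in Step 1 complete the proof.
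\end{proof}

\section{The Child Selection Process}\label{S:child}

In this section we prove the lower bound.

\begin{theorem}\label{T3}
Under Assumption \ref{A} there is an $\eps_0>0$ with the following property. Suppose that $\pi$ has a $k$-splitting at scale $\eps_0$. Then there is a set of directions of Hausdorff dimension at least $\frac12$ in each of which $X$ is partitioned into $k$ invariant sets of positive measure.
\end{theorem}

Fix two non-parallel vectors $v',v''\in\cP$. For $v\in\{v',v''\}$ fix $A_v\in\SL(2,\R)$ with $A_vv=(1,0)$. In these coordinates the derivative of $P_v^a$ is $(x,y)\mapsto(x+ay,y)$. Set
\[ \eps_j:=2^{-j}\eps_0,\qquad Q_j:=\eps_j^{-C_2},\qquad R_j:=4Q_j^2,\qquad S_j:=\big\lceil e^{(j+j_0)^2}\big\rceil. \]
The numbers $Q_j$ are unrelated to those of Section \ref{S:improve}. We choose $C_2$ large, then $\eps_0$ small, and then $j_0$ large. In this section implied constants may also depend on $\eps_0$ and $j_0$ when they appear in exponents.

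\begin{defn}[Child Selection Process]
A \emph{node} of generation $j$ is a triple $(\psi,v,\lambda)$, where $\psi\in\Aff(Y)$, $v\in\{v',v''\}$, and $\lambda$ is a labeling at scale $\eps_j$ for $\psi\pi$. The \emph{slope} of a direction $\phi$ at this node is $\mu(\phi):=x/y$, where $(x,y)$ is the image under $A_vD\psi$ of a vector in direction $\phi$. The root is $(\mathrm{id},v',\lambda_0)$, where $\lambda_0$ is the given splitting. The children of a node are chosen as follows.
\begin{enumerate}
\item By the pigeonhole principle, at least $(\eps_j/2)^nS_j-1$ integers $1\le a\le S_j$ satisfy $\|a\theta_v(\psi p_i)\|\le\eps_j$ for all $i$. Discard those below $\sqrt{S_j}$, and thin the rest so that they are at least $3R_j$ apart. At least $m_j:=\lceil\eps_j^{C}S_j\rceil\ge2$ remain.

\item For each remaining $a$, Lemma \ref{L:twist} gives a labeling $\lambda'$ at scale $O(\eps_j)$ for $P_v^a\psi\pi$. Proposition \ref{P:improve} then gives $\psi_a\in\Aff(Y)$ with $|D\psi_a|\le\eps_j^{-C}$, and a labeling $\lambda^*$ at scale $\eps_{j+1}$ for $\psi_aP_v^a\psi\pi$. Both labelings agree with $\lambda$ outside a set of measure $O(\eps_j^c)$.

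\item Since $v'$ and $v''$ are independent, one of them, say $v^*$, satisfies $|D\psi_a(v)\times v^*|\ge c/|D\psi_a|$. For $C_2$ large, the matrix $N:=A_{v^*}D\psi_aA_v^{-1}$ then satisfies $|N|\le Q_j$, and the second coordinate of $N^{-1}(1,0)$ has absolute value at least $Q_j^{-1}$.

\item The child corresponding to $a$ is $(\psi_aP_v^a\psi,\ v^*,\ \lambda^*)$. Its \emph{interval} is the set of directions $\phi$ with $|\mu(\phi)+a|\le R_j$.
\end{enumerate}
\end{defn}

\begin{lemma}[Interval Facts]\label{L:intervals}
The following hold for the child selection process.
\begin{enumerate}
\item The interval of a child contains the intervals of its own children.
\item Let $t_j:=\sum_{i<j}\log S_i$. The intervals of the children of a node of generation $j$ are separated by angles of at least $\exp(-2t_j-O(j^2+1))$.
\item Suppose that $\phi$ lies in all the intervals along an infinite branch, and let $e_\phi$ be a unit vector in direction $\phi$. Let $\psi_j':=P_v^a\psi$, where $(\psi,v,\lambda)$ is the $j$th node of the branch and $a$ determines the next one. Then $|D\psi_j'(e_\phi)|\to0$.
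\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mu^*$ be the slope at the child. Then $(\mu+a,1)$ is proportional to $N^{-1}(\mu^*,1)$. If $|\mu^*|\ge2Q_j^2$, then the first coordinate of the latter vector is at most $2Q_j|\mu^*|$ in absolute value. The second is at least
\[ \frac{|\mu^*|}{Q_j}-Q_j\ge\frac{|\mu^*|}{2Q_j}. \]
Hence $|\mu+a|\le R_j$. On the intervals of the next generation we have
\[ |\mu^*|\ge\sqrt{S_{j+1}}-R_{j+1}\ge\tfrac12\sqrt{S_{j+1}}\ge2Q_j^2, \]
since $j_0$ is large.

(2) Passing from generation $i$ to generation $i+1$ multiplies $|A_vD\psi|$ by at most $2S_iQ_i$. So $\log|A_vD\psi|\le t_j+O(j^2+1)$ in generation $j$. Directions in the intervals of different children have slopes $\mu_1,\mu_2$ with $|\mu_1|,|\mu_2|\le2S_j$ and $|\mu_1-\mu_2|\ge1$. The vectors $(A_vD\psi)^{-1}(\mu_1,1)$ and $(A_vD\psi)^{-1}(\mu_2,1)$ have cross product at least $1$ in absolute value, and length at most $3S_j|A_vD\psi|$. Since $\log S_j=O(j^2+1)$, the bound follows.

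(3) Let $\mu_j$ be the slope of $\phi$ at the $j$th node, and let $V_j:=(A_vD\psi)^{-1}(\mu_j,1)$. This vector has direction $\phi$. We have $V_{j+1}=\beta V_j$, where $\beta N(\mu_j+a,1)=(\mu_{j+1},1)$. Therefore
\[ |\beta|\ge\frac{\sqrt{S_{j+1}}}{2Q_j(R_j+1)} , \]
and $\log|V_j|\ge cj^3$ for large $j$. On the other hand, $A_vD\psi_j'(V_j)=(\mu_j+a,1)$ has length at most $R_j+1=e^{O(j+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\mathcal D$ be the set of directions that lie in all the intervals along some infinite branch.

\step{Step 1: Every direction in $\mathcal D$ has $k$ invariant sets.}

Let $\lambda_j'$ be the labeling for $\psi_j'\pi$ produced in part (2) of the child selection process. Consecutive labelings differ on a set of measure $O(\eps_j^c)$. So they converge in measure to a function $\lambda_\infty$. If $\eps_0$ is small, then $\lambda_\infty$ differs from $\lambda_0$ on a set of measure less than $\frac1{4d}$. It therefore takes each of the $k$ values of $\lambda_0$ on a set of positive measure.

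Fix a time $\tau$. By Lemma \ref{L:intervals} (3), an orbit segment of duration $\tau$ in direction $\phi$ maps under $\psi_j'\pi$ to a segment whose length tends to $0$. The labeling $\lambda_j'$ is constant along the orbit segment unless this image meets the $O(\eps_j)$-neighborhood of $\psi_j'(B)$. The set of starting points for which that happens has measure tending to $0$. Hence $\lambda_\infty$ is invariant under the time $\tau$ map, up to a null set. As $\tau$ is arbitrary, the level sets of $\lambda_\infty$ give the required partition.

\step{Step 2: The set $\mathcal D$ has Hausdorff dimension at least $\frac12$.}

We use the following standard estimate \cite[Example 4.6]{Fa}. Suppose that in a nested family of intervals, each interval of generation $j$ contains at least $m_j\ge2$ intervals of the next generation, separated by gaps of at least $g_j$, where $g_j$ decreases. Then the limit set has dimension at least
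\[ \liminf_{j\to\infty}\frac{\log(m_0\cdots m_{j-1})}{-\log(m_jg_j)} . \]
Here the numerator is $t_j-O(j^2)$. By Lemma \ref{L:intervals} (2) the denominator is at most $2t_j+O(j^2)$. Since $t_j$ is asymptotic to $j^3/3$, the lower limit is at least $\frac12$.
\end{proof}

\section{Ergodic measures produce splittings}\label{S:converse}

The converse is a version for covers of Masur's criterion \cite{Ma}. This is where the lattice property is needed.

\begin{prop}\label{P:converse}
Let $Y$ be a lattice surface. Suppose that a minimal direction $\phi$ on $X$ has $k$ ergodic invariant probability measures. Then for every $\eps>0$ there is a $\psi\in\Aff(Y)$ such that $\psi\pi$ has a $k$-splitting at scale $\eps$.
\end{prop}

\begin{proof}
The direction $\phi$ is not periodic on $Y$. By Veech \cite{V89}, the flow on $Y$ is uniquely ergodic and its Teichm\"uller geodesic is recurrent. Every invariant probability measure on $X$ projects to the area of $Y$, and so is at most $d\cdot m$. Hence the ergodic measures are the normalized restrictions of $m$ to invariant sets $E_1,\dots,E_k$. These sets partition $X$ up to a null set, and each has measure at least $\frac1d$.

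Rotate so that $\phi$ is vertical, and let $g_t=\mathrm{diag}(e^t,e^{-t})$. By recurrence there are $t_i\to\infty$ and $\psi_i\in\Aff(Y)$ such that the matrices $h_i:=g_{t_i}(D\psi_i)^{-1}$ converge. Pass to a subsequence along which $\psi_i(B)$ converges to a finite set $B_\infty$.

Choose $r<\eps/2$ so small that the closed $r$-balls about $B_\infty$ are disjoint discs. Let $Y^\circ$ be their complement. For large $i$ the cover $\psi_i\pi$ is unbranched over $Y^\circ$. Since $Y^\circ$ has finitely many covers of degree $d$, we may identify all these restrictions with a single, possibly disconnected, cover $X^\circ$.

Fix $E=E_l$, and let $f_i$ be its indicator function, viewed on $X^\circ$ through the $i$th identification. Consider a small parallelogram in $X^\circ$ with sides in the directions $h_i^{-1}(1,0)$ and $h_i^{-1}(0,1)$. The function $f_i$ is constant along the second direction, which is the direction of the flow. Segments in the first direction have length $O(e^{-t_i})$ on $X$.

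Approximate the indicator function of $E$ in $L^1(m)$ by a Lipschitz function on $X$. Along these segments the Lipschitz function varies by an amount tending to $0$. It follows that the $L^1$ distance on the parallelogram from $f_i$ to the constants tends to $0$. After passing to a subsequence, $f_i$ therefore converges in $L^1(X^\circ)$ to a locally constant function with values in $\{0,1\}$.

Doing this for each $l$ partitions the components of $X^\circ$ into $k$ classes. If $r$ is small, each class is nonempty, because $m(E_l)\ge\frac1d$. Each class then contains a full sheet over $Y^\circ$, so it has measure at least $\frac1{2d}$. Extend this partition measurably over the discs. For large $i$ the result is a $k$-splitting for $\psi_i\pi$ at scale $2r<\eps$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S:T1}

The Veech group of a lattice surface contains parabolic and hyperbolic elements. Its traces are all rational only if the surface covers a torus \cite{GJ}. So a non-arithmetic lattice surface satisfies Assumption \ref{A}.

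\begin{proof}[Proof of Theorem \ref{T2}]
Let $\eps_0$ be as in Theorem \ref{T3}. Part (1) is Proposition \ref{P:converse} with $\eps=\eps_0$.

For part (2), apply Theorem \ref{T3} to a cover $\psi\pi$ that has a $k$-splitting at scale $\eps_0$. The translation structures that $\pi$ and $\psi\pi$ induce on $X$ differ by a linear map, so their directions correspond under a projective map. We obtain a set of directions of dimension at least $\frac12$ in which there are $k$ disjoint invariant sets of positive area. These directions lie in $\NE(X)$, and all but countably many are minimal. The minimal ones have at least $k$ ergodic measures, hence exactly $k$ by part (1). The matching upper bound is Masur's theorem \cite{Ma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $k$ be as in Theorem \ref{T2}. If $k=1$, then every minimal direction is uniquely ergodic, and only countably many directions are not minimal. If $k\ge2$, then $\NE(X)$ has dimension at least $\frac12$. It is contained in $\NUE(X)$, which has dimension at most $\frac12$.
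\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The unfolding $Y$ of a regular $N$-gon is a lattice surface \cite{V92}. Its Veech group contains a rotation of trace $2\cos(2\pi/N)$. This number is irrational for $N=5$ and for $N\ge7$, so $Y$ is non-arithmetic.

Fold the two rooms onto one. This exhibits the unfolding of the table as two copies of $Y$, cut along the lifts of the door and glued crosswise. It is a double cover that is unbranched outside $\Sigma$ and the endpoints of these lifts. The number of endpoints is bounded in terms of $N$. Labeling each point by its room gives a $2$-splitting, at a scale that tends to zero with the width of the door. Now apply Theorem \ref{T2}.
\end{proof}

\end{document}
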